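\documentclass{amsart}
\usepackage{amsmath,amssymb,amsfonts,amsthm}

\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{rema}[prop]{Remark}

\def\<{\langle}
\def\>{\rangle}
\def\R{\mathbb R}
\def\eps{\varepsilon}

\begin{document}
\title{Uniqueness of closed hypersurfaces of prescribed $\sigma_k$ curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study two classical uniqueness problems for the equation $\sigma_k(\kappa)=f(\nu)$.
We prove that a closed connected immersed hypersurface in $\R^{n+1}$ with constant $\sigma_k$,
$2\le k\le n$, is a round sphere. The case $k=2$ answers Yau's question on hypersurfaces of constant
scalar curvature. We also prove that for $1\le k\le n-2$ a strictly convex hypersurface is not
determined by $\sigma_k$ as a function of the normal. This answers in the negative a question that
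goes back to Alexandrov and Chern.
\end{abstract}
\maketitle

\section{Introduction}

Our subject is the extent to which a closed hypersurface is determined by one of its curvature
measures. Let $X:M\to\R^{n+1}$, $n\ge2$, be a smooth immersion of a closed connected $n$-manifold,
with unit normal $\nu$, induced metric $g$ and principal curvatures
$\kappa=(\kappa_1,\dots,\kappa_n)$. Up to normalization, its $(n-k)$-th curvature measure is
\[
\mathcal C_{n-k}(M,\beta)=\int_\beta\sigma_k(\kappa)\,d\mu_g ,
\]
where $\sigma_k$ is the $k$-th elementary symmetric function. The natural class for this measure
consists of the $k$-convex hypersurfaces, for which $\kappa$ lies everywhere in
\[
\Gamma_k=\{\lambda\in\R^n:\ \sigma_1(\lambda)>0,\dots,\sigma_k(\lambda)>0\}.
\]

Guan, Li and Li \cite{GLL} carry $\mathcal C_{n-k}$ to $\mathbb S^n$ by the radial map. They show
that, for $1\le k<n$, each positive $C^2$ density comes from exactly one star-shaped $k$-convex
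hypersurface. In that problem two solutions can be compared by a dilation, and the linearized
operator is invertible. They also ask for curvature estimates for the general equation
$\sigma_k(\kappa)=f(X,\nu)$; see \cite{GRW,Yan,Yang} for progress on this side of the theory.

We consider the translation invariant way of prescribing the same measure,
$d\mathcal C_{n-k}=f(\nu)\,d\mu_g$, that is,
\begin{equation}\label{equ}
\sigma_k(\kappa)=f(\nu).
\end{equation}
Comparison by dilation does not give uniqueness here. There are two classical questions.

\medskip
\noindent{\bf Q1:} {\it If $f$ is constant, is every closed immersed solution of (\ref{equ}) a round
sphere?}

\smallskip
\noindent{\bf Q2:} {\it For a given positive $f$, do any two closed strictly convex solutions of
(\ref{equ}) differ by a translation?}
\medskip

For $k=1$ the answer to {\bf Q1} is negative, by the examples of Hsiang \cite{Hs} and Wente
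\cite{We}. For $k=2$ the equation says that the scalar curvature is constant, and {\bf Q1} was posed
by Yau \cite[Problem 31]{Y}. Positive answers were obtained for star-shaped hypersurfaces by Hsiung
\cite{Hsiung} and, when $k=2$, for nonnegatively curved ones by Cheng and Yau \cite{CY}. The
principal result is the following. It is due to Alexandrov for $k=1$, and to Ros, Korevaar and
Montiel--Ros for $k\ge2$.

\medskip
\noindent{\bf Theorem A.} {\it (Embedded hypersurfaces \cite{A2,R1,R2,MR}) A closed connected
embedded hypersurface with constant $\sigma_k$ in Euclidean space, hyperbolic space or an open
hemisphere is a geodesic sphere.}
\medskip

Question {\bf Q2} goes back to Alexandrov \cite{A1} and Chern \cite{Ch}. An account is given by
B. Guan and P. Guan \cite{GG}, who proved that a strictly convex solution exists when $f$ is
invariant under a group of isometries of $\mathbb S^n$ with no common fixed point. Uniqueness is
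classical in two cases.

\medskip
\noindent{\bf Theorem B.} {\it (Gauss curvature, and surfaces \cite{Sch,A1,GWZ}) The answer to
{\bf Q2} is positive if $k=n$ or $n=2$.}
\medskip

To our knowledge, {\bf Q1} for $k\ge2$ and {\bf Q2} for $n\ge3$ have not been decided in general.
Our first result removes embeddedness from Theorem A for every $k\ge2$. From now on $N$ stands for
$\R^{n+1}$, $\mathbb H^{n+1}$ or an open hemisphere of $\mathbb S^{n+1}$.

\begin{theo}\label{sphere thm}
Let $2\le k\le n$, and let $X:M\to N$ be a smooth immersion of a closed connected $n$-manifold with
$\sigma_k(\kappa)$ constant. Then $X$ is an embedding onto a geodesic sphere. In particular, the round
spheres are the only closed connected immersed hypersurfaces of constant scalar curvature in
$\R^{n+1}$.
\end{theo}

The reason is a global property of $2$-convex hypersurfaces, which involves no equation.

\begin{theo}\label{filling thm}
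Let $n\ge2$, and let $X:M\to N$ be a smooth immersion of a closed connected $n$-manifold, with unit
normal $\nu$. Suppose that at every point
\begin{equation}\label{cond}
\sigma_1(\kappa)-\kappa_i>0,\qquad i=1,\dots,n.
\end{equation}
Then there are a compact $(n+1)$-manifold $\Omega$ with $\partial\Omega=M$ and an immersion
$\Phi:\Omega\to N$ extending $X$, for which $\nu$ is the outer normal. This applies to every
$k$-convex immersion with $k\ge2$.
\end{theo}

Condition (\ref{cond}) cannot be weakened to $\sigma_1>0$, since by \cite{A2} the examples of Hsiang
and Wente bound no immersed domain. The closest earlier result is due to Gromov \cite{Gr}. He obtains
an immersed filling when, roughly, more than half of the principal curvatures are nonnegative. Combined
with the proof of Theorem A, this covers Theorem \ref{sphere thm} in $\R^{n+1}$ for $k$ above about
$n/2$. Condition (\ref{cond}) allows $n-2$ negative principal curvatures. For $n=3$ it is the
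condition under which Huisken and Sinestrari \cite{HS} show, by mean curvature flow with surgery,
that $M$ bounds a handlebody.

We construct $\Omega$ by sweeping $M$ with parallel hyperplanes, as in the Morse-theoretic proof of
the Hartogs extension theorem \cite{MP}. By (\ref{cond}) the slices of $M$ are mean convex. The second
variation argument of Frankel and Lawson \cite{Fr,La} then prevents two sheets of a slice from
approaching each other through the region already filled.

Our second main result concerns {\bf Q2}.

\begin{theo}\label{nonuniq thm}
Let $n\ge3$ and $1\le k\le n-2$. There are two closed, origin-symmetric, real analytic hypersurfaces
in $\R^{n+1}$ with positive principal curvatures which are not congruent, and which have the same
$\sigma_k(\kappa)$ at points with the same outer normal.
\end{theo}

Thus the mean curvature, as a function of the normal, determines a convex surface in $\R^3$, but it
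does not determine a convex hypersurface in any higher dimension. We do not settle {\bf Q2} for
$k=n-1\ge2$. The symmetry of our examples is suggested by the function
$(x_1^2+x_2^2-x_3^2-x_4^2)/|x|$, which is known to solve a linear elliptic equation in $\R^4$; see
\cite{HNY}.

Section 2 collects notation and standard formulas. Theorems \ref{filling thm} and \ref{sphere thm}
are proved in Section 3. Theorem \ref{nonuniq thm} is proved in Section 4, which is independent of
Section 3.

\section{Preliminaries}

Let $c\in\{0,-1,1\}$ be the curvature of $N$. The second fundamental form is
$h(Z,Z')=\<\nabla_Z\nu,Z'\>$, so that geodesic spheres have positive curvature for the outer normal.
Write $H=\sigma_1(\kappa)$ and $H_j=\sigma_j(\kappa)/\binom nj$. The cone $\Gamma_k$ is the component
of $\{\sigma_k>0\}$ that contains the positive cone. For $k\ge2$ and $\kappa\in\Gamma_k$ we have the
Maclaurin inequalities
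\begin{equation}\label{Mac}
H_1\ge H_{k-1}^{1/(k-1)}\ge H_k^{1/k},
\end{equation}
and the second is strict unless $\kappa_1=\dots=\kappa_n$.

Let $\varrho$ be the distance from a point $o\in N$, which is the pole if $N$ is a hemisphere. For
$c=0,-1,1$ put, respectively,
\[
V=1,\ \cosh\varrho,\ \cos\varrho,\qquad
Y=\varrho\,\partial_\varrho,\ \sinh\varrho\,\partial_\varrho,\ \sin\varrho\,\partial_\varrho .
\]
Then $V>0$, $\operatorname{div}Y=(n+1)V$ and $\Delta V+(n+1)cV=0$. Every closed immersed hypersurface
satisfies the Minkowski formula (see \cite{Hsiung,MR})
\begin{equation}\label{Mink}
\int_MVH_{k-1}\,d\mu_g=\int_MH_k\<Y,\nu\>\,d\mu_g .
\end{equation}

\begin{lemm}\label{algebra}
If $M$ is closed and connected and $\sigma_k(\kappa)$ is constant, then $M$ is $k$-convex for one of
the normals $\pm\nu$. Every $\kappa\in\Gamma_2$ satisfies (\ref{cond}). If (\ref{cond}) holds, then
$h$ has positive trace on every tangent $(n-1)$-plane and has at least two positive eigenvalues.
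\end{lemm}

\begin{proof}
At a point farthest from $o$, all $\kappa_i$ are positive for the normal pointing away from $o$. So
the constant is positive, and $\kappa$ stays in $\Gamma_k$ by connectedness. In $\Gamma_2$ we have
$H>0$ and $H^2=|\kappa|^2+2\sigma_2>\kappa_i^2$, which gives (\ref{cond}). The trace of $h$ on the
orthogonal complement of a unit vector $e$ is $H-h(e,e)\ge H-\max_i\kappa_i$. If this last number is
positive, then so is the second largest $\kappa_i$.
\end{proof}

A closed hypersurface in $\R^{n+1}$ with positive principal curvatures is described by its support
function $u$ on $\mathbb S^n$. The matrix $W_u=\nabla^2u+uI$ is positive definite, with eigenvalues
$1/\kappa_i$. Conversely, every $u$ with $W_u>0$ arises in this way. Equation (\ref{equ}) prescribes
\[
F(u)=-\log\sigma_k(W_u^{-1}).
\]
In a frame which diagonalizes $W_u$, the linearization of $F$ is the elliptic operator
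\begin{equation}\label{lin}
L_uv=\sum_iw_i\frac{(W_v)_{ii}}{(W_u)_{ii}},\qquad
w_i=\frac{\kappa_i}{\sigma_k}\frac{\partial\sigma_k}{\partial\kappa_i}>0,\qquad\sum_iw_i=k .
\end{equation}

\section{The filling and the proof of Theorem \ref{sphere thm}}

Let $X:M\to N$ satisfy (\ref{cond}). By the Klein model or by central projection, we regard $N$ as a
convex open subset of $\R^{n+1}$ in which geodesics are straight. Affine hyperplanes are then totally
geodesic. Let $\nu_0$ be the Euclidean unit normal on the same side as $\nu$. The Euclidean second
fundamental form is a positive multiple of $h$. Lengths of paths are always measured in the metric
of $N$.

By Sard's theorem we may assume, after a rotation, that $\pm e_{n+1}$ are regular values of $\nu_0$.
Then the height $x_{n+1}\circ X$ is a Morse function. We call $t\in\R$ {\it regular} if it is not one
of its finitely many critical values.

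Set $\Psi(x,r)=X(x)-r\nu_0(x)$, and identify $M$ with $M\times\{0\}$. Let $d$ be the intrinsic
distance on $M$, with balls $B(x,\cdot)$. Fix $a,\eps_0>0$ so that
\begin{equation}\label{inj}
\Psi\ \text{embeds}\ B(x,3a)\times(-\eps_0,\eps_0)\ \text{in}\ N\ \text{for every}\ x\in M .
\end{equation}
The inner collar is $C=M\times[0,\eps_0)$. For $A\subset M\times(-\eps_0,\eps_0)$ and a compact
interval $I$, put $A_I=A\cap\Psi^{-1}(\R^n\times I)$. We allow $I=\{t\}$, and then write $A_t$.

A {\it filling over $I$} is a compact Hausdorff space $\Omega\supset M_I$, possibly empty, with a
continuous map $\Phi:\Omega\to\R^n\times I$ such that
\begin{itemize}
\item[(i)] an open neighborhood of $M_I$ in $\Omega$ is identified with an open neighborhood of $M_I$
in $C_I$, and $\Phi=\Psi$ there;
\item[(ii)] $\Phi:\Omega\setminus M_I\to\R^n\times I$ is a local homeomorphism.
\end{itemize}
Such a map $\Phi$ is locally injective. Hence its fibers are discrete, and a path has at most one
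lift with a given initial point. A filling can be restricted to a subinterval. Fillings over
$[t_0,t_1]$ and $[t_1,t_2]$ with the same restriction to $\{t_1\}$ glue to a filling over
$[t_0,t_2]$.

Let $t$ be regular and let $D$ be a filling over $\{t\}$. Then $D$ is a smooth compact $n$-manifold
with boundary $M_t$, immersed in a hyperplane. By (ii), a nonconstant affine function on this
hyperplane takes its maximum over $D$ on $M_t$. So $\Phi(D)$ lies in the convex hull of $X(M_t)$, and
hence in $N$. We give $D$ the induced metric, which has constant curvature $c$.

By Lemma \ref{algebra} there is $m>0$ such that the trace of $h$ on every tangent $(n-1)$-plane is at
least $m$. By (\ref{inj}) and compactness we can fix $\ell>0$ with $(n-1)\ell<2m$ and
\begin{equation}\label{gap}
\operatorname{dist}_N(X(x),X(x'))>\ell\quad\text{whenever}\quad a\le d(x,x')\le2a .
\end{equation}

The main estimate is the following. Its constants depend neither on $t$ nor on $D$.

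\begin{lemm}\label{key lemma}
Let $t$ be regular and let $D$ be a filling over $\{t\}$. If $x,x'\in M_t$ are joined in $D$ by a
path of length at most $\ell$, then $d(x,x')<a$.
\end{lemm}

\begin{proof}
Suppose not. Among the paths in $D$ whose endpoints $x,x'$ lie in $M_t$ and satisfy $d(x,x')\ge a$,
there is a shortest one $\gamma$, by compactness. Its length $l$ satisfies $0<l\le\ell$. By
(\ref{gap}) we have $d(x,x')>2a$.

If $\gamma$ met $M_t$ at an intermediate point $x''$, then $d(x,x'')\ge a$ or $d(x'',x')\ge a$, and
a proper part of $\gamma$ would be a shorter competitor. So $\gamma$ meets $\partial D$ only at its
ends. Since $d(x,x')>2a$, all nearby paths with ends on $\partial D$ are competitors. Therefore
$\gamma$ is a geodesic, orthogonal to $\partial D$ at both ends, with nonnegative second variation.
Summing the second variations along $n-1$ parallel orthonormal fields normal to $\gamma$, we get
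\begin{equation}\label{second var}
0\le-(n-1)c\,l-H_D(x)-H_D(x').
\end{equation}
Here $H_D$ is the trace of the second fundamental form $h_D$ of $\partial D$ in $D$, for the outer
normal $\nu_D$.

The hyperplane is totally geodesic, so $h=\<\nu,\nu_D\>h_D$ on $TM_t$. By (i) we have
$0<\<\nu,\nu_D\>\le1$. Hence $H_D\ge m$, and the right side of (\ref{second var}) is at most
$(n-1)\ell-2m<0$. This is a contradiction.
\end{proof}

Next we show that $D$ contains the slice of a collar of fixed width, even when $t$ is close to a
critical value.

\begin{lemm}\label{collar lemma}
There is $\eps\in(0,\eps_0)$ with the following property. For every regular $t$ and every filling $D$
over $\{t\}$, the identity of $M_t$ extends to an open embedding
\[
\iota:C_t\cap\{r<\eps\}\to D\quad\text{with}\quad\Phi\circ\iota=\Psi .
\]
\end{lemm}

\begin{proof}
{\it Step 1.} Call a compact neighborhood $Q$ in $C$ of a point of $M$ {\it standard} if its
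projection to $M$ has diameter less than $a$ and if, for every regular $t$, there is a continuous
surjection
\[
\Gamma:(Q\cap M_t)\times[0,1]\to Q_t
\]
with connected fibers and the following properties. Each path $\Gamma(x,\cdot)$ starts at $x$, its
image under $\Psi$ has length at most $\ell/2$, and it is either constant or lies in $\{r>0\}$ at all
positive times.

We claim that every $p\in M$ has arbitrarily small standard neighborhoods. Near $p$ we identify $C$
with its image under $\Psi$. If $p$ is not a critical point of the height, choose a short horizontal
vector $\omega$ with $\omega\cdot\nu_0(p)<0$ and a small compact neighborhood $S$ of $p$ in $M$. Take
$Q=\{x+s\omega:x\in S,\ 0\le s\le1\}$ and $\Gamma(x,s)=x+s\omega$.

Let $p$ be a critical point at height $t_0$, with $\nu_0(p)=\pm e_{n+1}$. Near $p$, the hypersurface
is a graph $x_{n+1}=t_0\mp b(x_1,\dots,x_n)$, and $C$ is the side
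$\{b\le\mp(x_{n+1}-t_0)\}$. The Hessian of $b$ at $p$ is the Euclidean second fundamental form. By
the Morse lemma there are horizontal coordinates $(y,z)\in\R^j\times\R^{n-j}$ with
$b=|y|^2-|z|^2$. Here $j\ge2$ by Lemma \ref{algebra}. For small $\delta>0$ take
\[
Q=\{|z|\le\delta,\ \ |x_{n+1}-t_0|\le\delta^2,\ \ |y|^2\le|z|^2\mp(x_{n+1}-t_0)\},
\]
and $\Gamma((y,z),s)=((1-s)y,z)$. The slice $Q_t$ is a union of $j$-balls, one for each admissible
$z$, and $\Gamma$ runs along their radii. A fiber of $\Gamma$ is a point, an interval (for a ball of
radius zero), or a sphere $\mathbb S^{j-1}$. All of these are connected, because $j\ge2$. This
proves the claim.

{\it Step 2.} Let $Q$ be standard and $x\in Q\cap M_t$. We lift the path $\Psi\circ\Gamma(x,\cdot)$
to $D$, starting at $x$. We may assume that the path is not constant. By (i) the lift exists for a
short time and enters $D\setminus M_t$. By (ii) and compactness it continues up to time $1$, unless it
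first reaches a point $x'\in M_t$ at a time $s\in(0,1]$. In that case $d(x,x')<a$ by Lemma
\ref{key lemma}. Moreover $\Psi(x',0)=\Psi(\Gamma(x,s))$, while $r>0$ at $\Gamma(x,s)$. This
contradicts (\ref{inj}).

So we obtain a lift $\tilde\Gamma$ of $\Psi\circ\Gamma$. It is continuous in $(x,s)$, by (i) near
$M_t$ and by continuation with (ii) elsewhere. It maps each fiber of $\Gamma$, which is connected,
into a fiber of $\Phi$, which is discrete. Hence it is constant on the fibers of $\Gamma$. Since
$\Gamma$ is a quotient map, $\tilde\Gamma$ descends to a continuous map $\iota_Q:Q_t\to D$. This map
fixes $Q\cap M_t$, satisfies $\Phi\circ\iota_Q=\Psi$, and sends $\{r>0\}$ into $D\setminus M_t$.

{\it Step 3.} If $Q'\subset Q$ are both standard, then $\iota_{Q'}=\iota_Q$ on $Q'_t$ by uniqueness
of lifts. Choose finitely many standard neighborhoods whose interiors in $C$ cover $M$. Then choose a
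second such family, so fine that any two of its members which meet lie in a single member of the
first. The maps $\iota_{Q'}$ of the second family agree on overlaps. Fix $\eps$ so that this family
covers $M\times[0,\eps]$. These choices do not depend on $t$ or $D$. We obtain a continuous map
$\iota$ on $C_t\cap\{r<\eps\}$ with $\Phi\circ\iota=\Psi$. By (i) and (ii) it is a local
homeomorphism.

Suppose $\iota(\zeta)=\iota(\zeta')$. The points $\zeta,\zeta'$ lie on paths as in Step 1, issuing
from some $x,x'\in M_t$. The lifts of these paths join $x$ to $x'$ in $D$ with total length at most
$\ell$. So $d(x,x')<a$, and both $\zeta$ and $\zeta'$ lie over $B(x,2a)$. Since
$\Psi(\zeta)=\Psi(\zeta')$, (\ref{inj}) gives $\zeta=\zeta'$.
\end{proof}

\begin{lemm}\label{extension lemma}
Let $t$ be regular and $I=[t,t']$ with $t<t'\le t+\eps/4$. Then every filling $D$ over $\{t\}$ is the
restriction of a filling over $I$.
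\end{lemm}

\begin{proof}
Let $\hat C=M\times(-\eps,\eps)$. By Lemma \ref{collar lemma} we regard $\hat C_t\cap\{r\ge0\}$ as an
open subset of $D$. Attach $\hat C_t\cap\{r\le0\}$ to $D$ along the compact set $M_t$. The result is a
Hausdorff space $\hat D$ which contains $\hat C_t$ as an open subset and maps to $\R^n$ by a local
homeomorphism. So we have a local homeomorphism $\Phi:\hat D\times I\to\R^n\times I$. We shall cut the
filling out of $\hat D\times I$.

Let $T_s$ be the flow on $\hat C$ of the vector field which corresponds to $e_{n+1}$ under $\Psi$.
Locally $r$ is a signed Euclidean distance function, so $|r(T_s\zeta)-r(\zeta)|\le|s|$. In particular
$T_s\zeta$ is defined if $|r(\zeta)|+|s|<\eps$. Put $U=\hat C_t\cap\{|r|<\eps/2\}$. The map
\[
T:U\times I\to\hat C_I,\qquad T(\zeta,s)=T_{s-t}\zeta,
\]
is injective and satisfies $\Psi\circ T=\Phi$. Hence it is an open embedding. Its image contains
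$\hat C_I\cap\{|r|<\eps/4\}$. Define
\[
\Omega=\{(\zeta,s)\in U\times I:\ r(T(\zeta,s))\ge0\}\ \cup\ \big((D\setminus U)\times I\big).
\]
The inequality holds strictly for all $s\in I$ when $r(\zeta)>\eps/4$, and it fails for all $s\in I$
when $r(\zeta)<-\eps/4$. So $\Omega$ is the union of the two compact sets
\[
\{(\zeta,s):|r(\zeta)|\le\eps/3,\ r(T(\zeta,s))\ge0\}
\quad\text{and}\quad\big(D\setminus\{r<\eps/3\}\big)\times I .
\]
For the same reason $\Omega\setminus T^{-1}(M_I)$ is open in $\hat D\times I$, which gives (ii). The
map $T$ gives the identification (i). The restriction of $\Omega$ to $\{t\}$ is $D$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{filling thm}.}
Choose regular values $t_0<t_1<\dots<t_J$ with gaps at most $\eps/4$, such that $X(M)$ lies in
$\R^n\times(t_0,t_J)$. Start from the empty filling over $\{t_0\}$. Extend it over $[t_0,t_1]$ by Lemma
\ref{extension lemma}, restrict to $\{t_1\}$, and repeat. Gluing the pieces, we get a filling
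$(\Omega,\Phi)$ over $[t_0,t_J]$.

The restriction to $\{t_J\}$ has compact and open image in $\R^n$, so it is empty. Therefore $\Phi$
is a local homeomorphism from $\Omega\setminus M$ to $\R^{n+1}$, and it agrees with $\Psi$ on a
neighborhood of $M$ in $C$. Pulling back the smooth structure makes $\Omega$ a compact manifold with
boundary $M$, and $\Phi$ an immersion with outer normal $\nu$. The image lies in the convex hull of
$X(M)$, hence in $N$. The last assertion of the theorem follows from Lemma \ref{algebra}. \qed

\bigskip

The remaining step is the argument of Ros \cite{R1} and Montiel--Ros \cite{MR}, carried out on the
abstract manifold $\Omega$. We give a version based on Weinberger's $P$-function \cite{Wb}, which
treats the three ambient spaces together.

\medskip

\noindent{\bf Proof of Theorem \ref{sphere thm}.}
If $M$ has no global unit normal, pass to the connected double cover which has one. The argument
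below shows that this cover is embedded, which is absurd. So we assume that $\nu$ exists. By Lemma
\ref{algebra} we may assume that $M$ is $k$-convex. Write $H_k=\lambda^k$ with $\lambda>0$. By
(\ref{Mac}) we have $H\ge n\lambda$.

Let $\Omega$ be given by Theorem \ref{filling thm}, and pull back the metric, $V$ and $Y$ to
$\Omega$. Every component of $\Omega$ has boundary, since a closed $(n+1)$-manifold does not immerse
in $\R^{n+1}$. The operator $\Delta+(n+1)c$ annihilates the positive function $V$, so it obeys the
maximum principle on $\Omega$. Hence the problem
\[
\Delta\varphi+(n+1)c\,\varphi=n+1\ \text{ in }\Omega,\qquad\varphi=0\ \text{ on }M
\]
has a smooth solution, and $\varphi_\nu>0$ on $M$. Put $P=|\nabla\varphi|^2-2\varphi+c\varphi^2$.
Bochner's formula gives
\[
\tfrac12\Delta P=|\nabla^2\varphi|^2-\frac{(\Delta\varphi)^2}{n+1}\ge0 .
\]
So $P$ attains its maximum at a point of $M$. At that point
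\[
0\le P_\nu=2\varphi_\nu(\varphi_{\nu\nu}-1)=2\varphi_\nu(n-H\varphi_\nu),
\]
and so $\varphi_\nu\le1/\lambda$ there. Since $P=\varphi_\nu^2$ on $M$, this bound holds on all of
$M$. By (\ref{Mink}), the divergence theorem and Green's formula,
\[
\int_MVH_{k-1}=\lambda^k(n+1)\int_\Omega V=\lambda^k\int_MV\varphi_\nu\le\lambda^{k-1}\int_MV .
\]
On the other hand $H_{k-1}\ge\lambda^{k-1}$ by (\ref{Mac}). So equality holds everywhere, and $M$ is
totally umbilic. Thus $X$ is a covering of a geodesic sphere. Since $n\ge2$, it is an embedding. \qed

\section{The linearized operator and the proof of Theorem \ref{nonuniq thm}}

We deform a ball into a body close to a product of two balls, and show that $L_u$ degenerates on the
way with a change of sign. A standard bifurcation argument then produces two solutions.

Let $n\ge3$. Fix $p,q\ge1$ with $p+q=n-1$, and let $G=O(p+1)\times O(q+1)$. Write the points of
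$\mathbb S^n$ as $(\cos\theta\,\omega_1,\sin\theta\,\omega_2)$, with $\omega_1\in\mathbb S^p$,
$\omega_2\in\mathbb S^q$ and $0\le\theta\le\pi/2$. The smooth $G$-invariant functions are the smooth
functions of $\theta$ which are even about $0$ and about $\pi/2$. Let $\mathcal U$ be the convex set
of such functions $u$ with $W_u>0$.

For $u\in\mathcal U$, the point of the hypersurface with the above normal is
$(x\omega_1,y\omega_2)$, where
\[
x=u\cos\theta-u'\sin\theta,\qquad y=u\sin\theta+u'\cos\theta .
\]
The principal radii are $r=u''+u$, $x/\cos\theta$ and $y/\sin\theta$, with multiplicities $1$, $p$ and
$q$. We have $x'=-r\sin\theta$ and $y'=r\cos\theta$. Let $w_0,w_1,w_2$ be the weights in (\ref{lin})
which belong to the three radii, so that $w_0+pw_1+qw_2=k$.

For an invariant function $v$, denote the relative variations of $x$, $y$ and $r$ by
\[
\xi=\frac{v\cos\theta-v'\sin\theta}x,\qquad\eta=\frac{v\sin\theta+v'\cos\theta}y,\qquad
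\rho=\frac{v''+v}r .
\]
Then
\begin{equation}\label{system}
\begin{gathered}
L_uv=w_0\rho+pw_1\xi+qw_2\eta,\\
\xi'=-\frac{r\sin\theta}x(\rho-\xi),\qquad\eta'=\frac{r\cos\theta}y(\rho-\eta).
\end{gathered}
\end{equation}
At $\theta=0$ we have $y/\sin\theta=r$ and $w_2=w_0$. It follows that
\begin{equation}\label{SL}
\frac{Ar}{w_0}L_uv=(Av')'+ABv,
\end{equation}
where $B$ and $\theta^{-q}A>0$ are smooth on $[0,\pi/2)$. The solutions of $L_uv=0$ which are $C^2$
up to $\theta=0$ are the solutions of the Volterra equation
\[
v(\theta)=v(0)-\int_0^\theta\frac1{A(s)}\int_0^sABv .
\]
So they are the multiples of a single solution $v^-$ on $[0,\pi/2)$, normalized by $v^-(0)=1$. In the
same way, the solutions which are $C^2$ up to $\pi/2$ are the multiples of a solution $v^+$ on
$(0,\pi/2]$, normalized by $v^+(\pi/2)=-1$.

For $v^-$ we have $\rho=\eta$ at $\theta=0$, and therefore
\begin{equation}\label{initial}
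\xi>0,\qquad-\frac\eta\xi=\frac{pw_1}{(q+1)w_0}>0\qquad\text{at }\theta=0 .
\end{equation}
Similarly $v^+$ has $\xi>0>\eta$ at $\theta=\pi/2$. For either solution the vector $(\xi,-\eta)$ never
vanishes. Let $\phi^\pm(\theta)$ be its continuous argument, chosen with $\phi^-(0)$ and
$\phi^+(\pi/2)$ in $(0,\pi/2)$. Define
\[
\delta(u)=\phi^-(\pi/4)-\phi^+(\pi/4),\qquad\phi_*=\arctan(p/q).
\]
By the Volterra equation, $\delta$ is continuous on $\mathcal U$ in the $C^\infty$ topology.

We shall use the symmetry which exchanges $p$ with $q$, $\theta$ with $\pi/2-\theta$, and $v$ with
$-v$. It exchanges $\phi^-$ with $\pi/2-\phi^+$, and $\phi_*$ with $\pi/2-\phi_*$.

\begin{lemm}\label{ball lemma}
For the unit sphere $u\equiv1$ we have $\delta(u)<0$.
\end{lemm}

\begin{proof}
All weights are equal, so $\rho=-p\xi-q\eta$. By (\ref{initial}), $\tan\phi^-(0)=p/(q+1)$, so
$\phi^-(0)<\phi_*$. At a point where $\phi^-=\phi_*$ we have $\xi>0>\eta$ and $p\xi+q\eta=\rho=0$.
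Then (\ref{system}) gives
\[
(p\xi+q\eta)'=p\,\xi\tan\theta-q\,\eta\cot\theta>0,
\]
which means that $(\phi^-)'<0$. So $\phi^-$ never reaches $\phi_*$. By symmetry $\phi^+>\phi_*$.
\end{proof}

The hypothesis on $k$ enters only in the next lemma.

\begin{lemm}\label{product lemma}
If $1\le k\le n-2$, there is a real analytic $u_1\in\mathcal U$ with $\delta(u_1)>0$ such that
\begin{equation}\label{min}
u_1\ \text{attains its minimum only at}\ \theta=\pi/2,\quad\text{and}\quad u_1''(\pi/2)>0 .
\end{equation}
\end{lemm}

\begin{proof}
We shall choose first a large $R\ge16$ and then a small $\eps\le1/4$. Define
$\alpha,\beta\in(0,\pi/2)$ by $R\sin\alpha=1$ and $R\cos\beta=2$, so that $\alpha<\pi/4<\beta$. Take a
smooth function $r$ with
\[
0<r\le R,\qquad r=R\ \text{ on }[0,\alpha]\cup[\beta,\pi/2],\qquad\int_\alpha^\beta r\le\eps,
\]
and set
\[
x(\theta)=\int_\theta^{\pi/2}r(s)\sin s\,ds,\qquad y(\theta)=\int_0^\theta r(s)\cos s\,ds,\qquad
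u=x\cos\theta+y\sin\theta .
\]
Then $u\in\mathcal U$, and $x,y,r$ are the quantities attached to it above. We have $2\le x\le3$ on
$[0,\beta]$ and $1\le y\le3/2$ on $[\alpha,\pi/2]$.

On $[0,\alpha]$ we have $y=R\sin\theta\le1$ and $w_2=w_0$. There are $q+1$ principal curvatures equal
to $1/R$, and $p$ equal to $\lambda=\cos\theta/x\in[1/4,1]$. So
\[
\sigma_k=\sum_i\binom pi\binom{q+1}{k-i}\lambda^iR^{i-k},
\]
and $pw_1$ is the average of $i$, weighted by the terms of this sum. Hence $pw_1\to\min\{k,p\}$ as
$R\to\infty$, uniformly in $\theta$ and $\eps$. Thus
\[
\Lambda:=\frac{pw_1}{(q+1)w_0}=\frac{pw_1}{k-pw_1}
\]
tends to $p/(k-p)$ if $k>p$, and to $+\infty$ if $k\le p$. Since $k<p+q$, the limit exceeds $p/q$ in
both cases. So there are constants $z>p/q$ and $\gamma>0$, depending only on $k,p,q$, with
$\Lambda\ge z+\gamma$ on $[0,\alpha]$ for all large $R$.

On this interval $v^-$ satisfies $\rho+q\eta+(q+1)\Lambda\xi=0$. By (\ref{initial}),
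$\phi^-(0)>\arctan z$. Consider a point of $(0,\alpha]$ where $\phi^-=\arctan z$, so that $\xi>0$ and
$\eta=-z\xi$. Put $\mu=(q+1)(\Lambda-z)\ge\gamma$. Then $\rho-\eta=-\mu\xi$ and
$\rho-\xi=-(\mu+z+1)\xi$. By (\ref{system}),
\[
(\eta+z\xi)'=\Big[-\mu\cot\theta+z\,\frac yx\,(\mu+z+1)\Big]\xi
\le\mu\Big[-\cot\alpha+2z\Big(1+\frac{z+1}\gamma\Big)\Big]\xi .
\]
This is negative for large $R$, which means that $(\phi^-)'>0$. So $\phi^-$ cannot descend to
$\arctan z$, and $\phi^-(\alpha)>\arctan z$. The symmetric argument applies on $[\beta,\pi/2]$, where
$x/y\le2$ and $\sin\theta/y\in[1/4,1]$. We can therefore fix $R$ and $\gamma_1>0$, independent of
$\eps$, such that
\[
\phi^-(\alpha)>\phi_*+\gamma_1,\qquad\phi^+(\beta)<\phi_*-\gamma_1 .
\]

On $[\alpha,\beta]$ the vector $\hat\kappa$ of the $n-1$ curvatures other than $1/r$ stays in a
compact subset of the positive cone, which depends only on $R$. Hence
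\[
w_0=\frac{\sigma_{k-1}(\hat\kappa)}{\sigma_{k-1}(\hat\kappa)+r\sigma_k(\hat\kappa)}
\]
has a positive lower bound independent of $\eps$. By (\ref{system}), every solution of $L_uv=0$
satisfies $|(\xi,\eta)'|\le Cr|(\xi,\eta)|$ there, with $C$ independent of $\eps$. So $\phi^\pm$ vary
by at most $C\eps$ on $[\alpha,\beta]$. For $C\eps<\gamma_1$ we conclude that $\delta(u)>0$.

We check (\ref{min}) for $u$. On $[\beta,\pi/2]$ we have $u=R-(R-y(\pi/2))\sin\theta$. This function
is strictly decreasing, with $u''(\pi/2)>0$ and $u(\pi/2)\le3/2$. Since $u$ is a support function,
$u\ge2\cos\theta+y(\beta)\sin\theta$ on $[0,\beta]$. The right side is concave, and its end values
$2$ and $u(\beta)$ both exceed $u(\pi/2)$.

Finally, the conditions $\delta>0$ and (\ref{min}) are open in $\mathcal U$. So we may take for $u_1$
a long partial sum of the Fourier series of $u$. It is a polynomial in $\cos2\theta$, hence real
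analytic on $\mathbb S^n$.
\end{proof}

Put $u_t=1-t+tu_1$ for $0\le t\le1$, and write $L_t$ and $v_t^\pm$ for the corresponding objects. By
continuity there is $\theta_1\in(\pi/4,\pi/2)$ with $v_t^+<0$ on $[\theta_1,\pi/2]$ for all $t$. Fix a
smooth function $\chi(\theta)\ge0$, not identically zero, with support in $(\theta_1,\pi/2)$. Let
$E^j$ be the space of $G$-invariant functions in $C^{j,1/2}(\mathbb S^n)$.

\begin{lemm}\label{iso lemma}
For each $t\in[0,1]$, the map
\[
E^2\times\R\to E^0\times\R,\qquad(v,s)\mapsto(L_tv-s\chi,\ v(0))
\]
is an isomorphism. If $L_tv=s\chi$, then $s=-b_t\,v(0)\sin\delta(u_t)$ for a constant $b_t>0$.
\end{lemm}

\begin{proof}
Let $L_tv=s\chi$. Then $v=v(0)v^-$ on $[0,\theta_1]$, and $v$ is a multiple of $v^+$ near $\pi/2$. By
(\ref{SL}),
\[
\big(A(v'v^+-v(v^+)')\big)'=s\,\frac{Ar}{w_0}\chi v^+ .
\]
Integrating from $\pi/4$ to a point near $\pi/2$, we get
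\[
v(0)\,\Big[A\big(v^-(v^+)'-(v^-)'v^+\big)\Big]_{\theta=\pi/4}=s\int\frac{Ar}{w_0}\chi v^+\,d\theta .
\]
The integral is negative. The vector $(x\xi,y\eta)$ is obtained from $(v,v')$ by a rotation, so the
bracket is a positive multiple of $\sin\delta(u_t)$. This proves the formula for $s$.

In particular $v(0)=0$ forces $s=0$, and then $v=v(0)v^-=0$. So the map is injective. For a large
constant $K$, the operator $L_t-K:E^2\to E^0$ is invertible by Schauder theory and the maximum
principle, since it commutes with $G$. Hence the map is Fredholm of index zero, and so it is an
isomorphism.
\end{proof}

\noindent{\bf Proof of Theorem \ref{nonuniq thm}.}
By Lemmas \ref{ball lemma} and \ref{product lemma} and the continuity of $\delta$, there are
$t_-,t_+\in(0,1]$ with
\[
-\pi<\delta(u_{t_-})<0<\delta(u_{t_+})<\pi .
\]
We apply Lemma \ref{iso lemma} and the implicit function theorem, uniformly in $t\in[0,1]$. For small
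$|\tau|$ we obtain a $C^1$ family $(v,s)(t,\tau)\in E^2\times\R$, vanishing at $\tau=0$, with
$W_{u_t+v}>0$ and
\[
F(u_t+v)-F(u_t)=s\chi,\qquad v(0)=\tau .
\]
Differentiating at $\tau=0$ gives $\partial_\tau s(t,0)=-b_t\sin\delta(u_t)$. So for small $\tau>0$
the numbers $s(t_-,\tau)$ and $s(t_+,\tau)$ have opposite signs. Hence $s(t,\tau)=0$ for some $t$
between $t_-$ and $t_+$. For this $t$ we have
\[
F(u_t+v)=F(u_t),\qquad v\not\equiv0 .
\]
The two hypersurfaces with support functions $u_t$ and $u_t+v$ therefore solve (\ref{equ}) with the
same $f$. They are origin-symmetric, because $-I\in G$. The function $u_t$ is analytic, hence so is
$f$. Then $u_t+v$ is analytic by elliptic regularity.

It remains to see that they are not congruent. A congruence must fix the common center, so it is an
orthogonal map. Property (\ref{min}) holds for $u_t$, uniformly for $t$ between $t_-$ and $t_+$. So it
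holds for $u_t+v$ when $\tau$ is small. Both support functions therefore attain their minimum exactly
on $\{0\}\times\mathbb S^q$. An orthogonal map carrying one to the other preserves this sphere, and so
belongs to $G$. This would give $v\equiv0$, a contradiction. \qed

\begin{rema}
When $k=n-1$, the limit of $\Lambda$ in the proof of Lemma \ref{product lemma} is exactly $p/q$, and the
construction breaks down. By Theorem B and Theorem \ref{nonuniq thm}, this is the only case of
{\bf Q2} left undecided. For $n\ge3$, does $\sigma_{n-1}(\kappa)$, as a function of the normal,
determine a closed strictly convex hypersurface up to translation?
\end{rema}

\end{document}
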